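\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\sm}{\setminus}

\title{Cycle packing in digraphs:\\ the Bermond--Thomassen conjecture holds for large $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bermond and Thomassen conjectured in 1981 that every digraph with minimum out-degree at least $2k-1$ contains $k$ vertex-disjoint directed cycles. The statement was known for $k\le 3$ and for special classes such as tournaments. In general, the best known sufficient out-degree was $(2+o(1))k$.

In this paper, we prove the conjecture, with the exact bound $2k-1$, for all sufficiently large $k$. We first give a stable form of the fractional version of the problem. From it we deduce that a counterexample contains a system of paths behaving like a complete digraph on almost $2k$ vertices. We then obtain the missing cycles by a rerouting argument which loses nothing in the degree count.
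\end{abstract}

\section{Introduction and related work}

\subsection*{Digraphs}
Our digraphs are finite and non-empty, and have no parallel arcs. Two opposite arcs are allowed and form a cycle of length two. It is convenient to allow loops as well: a loop is a cycle, and contributes one to the out-degree. This only makes our result stronger. Paths and cycles are directed, and \emph{disjoint} means vertex-disjoint. The minimum out-degree of a digraph $H$ is written $\delta^+(H)$.

\subsection*{Considered problem}
Let $f(k)$ be the least integer such that every digraph $H$ with $\delta^+(H)\ge f(k)$ has $k$ disjoint cycles. The loopless complete digraph on $2k-1$ vertices shows that $f(k)\ge 2k-1$. The conjecture of Bermond and Thomassen~\cite{BT} asserts that $f(k)=2k-1$ for every $k$.

\subsection*{Related work}
Our starting point is the study by Bessy, Bougeret and Thiebaut~\cite{BBT18} of cycle packing in tournaments and of its duality with feedback sets (see also~\cite{Bessy21}). They show that a maximum arc-disjoint packing is hard to compute even in tournaments. This leads one to ask how large a packing can be guaranteed by a simple local condition, and the Bermond--Thomassen conjecture is the central question of this kind.

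Thomassen~\cite{Tho} proved that $f(k)$ is finite and that $f(2)=3$. Lichiardopol, P\'or and Sereni~\cite{LPS} proved that $f(3)=5$. The conjecture holds for tournaments~\cite{BJBT} and for bipartite tournaments~\cite{BLL}. For general digraphs, Alon~\cite{Alon} obtained $f(k)\le 64k$ and Buci\'c~\cite{Buc} obtained $f(k)\le 18k$. The closest earlier result is the recent theorem of Bang-Jensen, Wang and Wang~\cite{BWW} that $f(k)=(2+o(1))k$. In another direction, Bessy, Muis, Sereni, Steiner and Wiederrecht~\cite{BMSSW} showed that out-degree $2k-1$ suffices if each of the $k$ cycles may have one arc in the wrong direction. To our knowledge, $f(k)$ had not been determined for any $k\ge4$.

One obstacle to an exact result is that extremal digraphs need not resemble the complete digraph. Bai and Manoussakis~\cite{BM} give examples of girth four, in which each vertex of a complete digraph is replaced by a vertex followed by a private layer of out-neighbours. Such layers can be iterated, so the complete digraph may only be visible through long paths.

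\subsection*{Our contributions}
We prove that $f(k)=2k-1$ for all $k\ge k_0$, where $k_0$ is an absolute constant (Theorem~\ref{thm:main}). The constant is very large, and the conjecture remains open for $4\le k<k_0$.

In Section~\ref{sec:weights} we bound the minimum out-degree of a digraph by the weight of a fractional feedback vertex set. A correction term shows that near-equality forces almost integral weights. In Section~\ref{sec:structure} we use this repeatedly to find, in a minimal counterexample, $2k-s$ disjoint paths which can be joined in pairs into cycles, where $s$ is polylogarithmic in $k$. In Section~\ref{sec:last} we find $s$ further cycles, each at the cost of only one of these paths.

Several tools are borrowed. The contraction in Lemma~\ref{lem:size} is Thomassen's~\cite{Tho}, and random partitions were used for this problem by Alon~\cite{Alon}. Growing balls around a vertex is classical for fractional cycle packing~\cite{Sey}, and so is rounding with an exponential potential~\cite{Rag}. Fractional packings also appear in~\cite{BWW}. We claim no novelty for Lemma~\ref{lem:weights} without its correction term, nor for the asymptotic estimate that it leads to. Our proof does not use any earlier bound on $f$.

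\section{Notations}
A vertex $x$ \emph{sees} $y$ if $xy$ is an arc, and \emph{misses} $y$ otherwise. We write $\deg_X(x)$ for the number of vertices of $X$ seen by $x$, and $N^-(x)$ for the set of vertices which see $x$. We often identify a path or a cycle with its vertex set. A path may consist of one vertex, and $P[u,v]$ is the subpath of $P$ from $u$ to $v$. In an \emph{in-tree}, every vertex except the root has one out-neighbour, its \emph{parent}. For a weight function $w$ we put $w(X)=\sum_{v\in X}w(v)$.

Besides Hall's theorem and Chernoff's bounds, we use three standard facts.
\begin{itemize}
\item (Dirac) A graph on $r$ vertices with minimum degree at least $r/2$ has a matching missing at most one vertex.
\item (Tur\'an) A graph on $r$ vertices with average degree at most $\Delta$ has an independent set of size at least $r/(\Delta+1)$.
\item (Erd\H{o}s and Rado~\cite{ER}) Among more than $j!\,(r-1)^j$ distinct sets of size $j$, there are $r$ whose pairwise intersections are all equal.
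\end{itemize}

\section{A stable fractional bound}\label{sec:weights}

\begin{lemma}\label{lem:weights}
Let $H$ be a digraph and let $w:V(H)\to[0,1]$ be such that every cycle has weight at least $2$. Then
\[
\delta^+(H)\le \sum_{v\in V(H)} w(v)-\frac1{16}\sum_{v\in V(H)} w(v)\bigl(1-w(v)\bigr).
\]
\end{lemma}

\begin{proof}
Write $V=V(H)$, $w_v=w(v)$ and $m(v)=w_v\bigl(1-(1-w_v)/16\bigr)$. Notice that $w_v\le m(v)\bigl(1+(1-w_v)/15\bigr)$. Suppose that $\delta^+(H)>m(V)$, with $|V|$ minimum. For a non-empty proper subset $B$ of $V$, let $\partial B$ be the set of vertices outside $B$ seen by some vertex of $B$. By minimality, some vertex of $B$ has at most $m(B)$ out-neighbours in $B$. Hence
\begin{equation}\label{eq:expand}
|\partial B|>m(V\sm B).
\end{equation}

For $u\ne v$, let $X_{uv}$ be the minimum of $2$ and of the least weight of a path from $u$ to $v$, where $w_u$ is not counted. We have $w_v\le X_{uv}\le 2$. Since a closed walk contains a cycle, we also have $X_{uv}+X_{vu}\ge2$.

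Fix $u$. For $0\le r<2$ let $B_r=\{u\}\cup\{v:X_{uv}\le r\}$. Every $v\in\partial B_r$ satisfies $X_{uv}-w_v\le r<X_{uv}$. Put $g(r)=5-w_u-r^2$, which lies in $(0,5]$ for $0\le r<2$, and $G(r)=\int_0^r g$. Integrating $|\partial B_r|\ge m(V\sm B_r)$ against $g$ gives
\begin{equation}\label{eq:root}
\sum_{v\ne u}\Bigl(\int_{X_{uv}-w_v}^{X_{uv}}g(r)\,dr-m(v)\,G(X_{uv})\Bigr)\ge0 .
\end{equation}
By~\eqref{eq:expand}, this inequality is strict if some $v\neq u$ has positive weight.

Consider one term, and write $X=X_{uv}=1+Z$. The integral equals $w_v\bar g$, where the mean value $\bar g=5-w_u-X^2+Xw_v-w_v^2/3$ lies in $[0,5]$. So the integral is at most $m(v)\bigl(\bar g+(1-w_v)/3\bigr)$. A direct expansion gives
\[
\bar g-G(X)=\Phi_{uv}(Z)-\frac{(1-w_v)(2-w_v)}3,\qquad\text{where }\ \Phi_{uv}(Z)=\frac{Z^3}3-(6-w_u-w_v)Z .
\]
Thus the term is at most $m(v)\Phi_{uv}(X_{uv}-1)$.

We multiply~\eqref{eq:root} by $m(u)$ and sum over $u$. As $H$ has a cycle, at least two vertices have positive weight, and we obtain
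\[
\sum_{u\ne v}m(u)m(v)\,\Phi_{uv}(X_{uv}-1)>0 .
\]
But $\Phi_{uv}=\Phi_{vu}$ is odd and decreasing on $[-1,1]$, and $(X_{uv}-1)+(X_{vu}-1)\ge0$. So the terms $(u,v)$ and $(v,u)$ have a non-positive sum, a contradiction.
\end{proof}

\section{Structure of a minimal counterexample}\label{sec:structure}

From now on $k$ is sufficiently large and $d=2k-1$. We suppose that some digraph with minimum out-degree at least $d$ does not have $k$ disjoint cycles. Let $D$ be such a digraph with the fewest vertices, let $V=V(D)$ and let $n=|V|$. After deleting arcs, every out-degree is exactly $d$. We set
\[
\ell=\lceil\ln d\rceil,\qquad \tau=\ell^{-122},\qquad \rho=\ell^{-7},\qquad M=2d/\ell^{8}.
\]

\subsection{Size and sampling}

\begin{lemma}\label{lem:size}
We have $n\le 2d^3$. In particular $\ln n\le4\ell$.
\end{lemma}

\begin{proof}
Every vertex has an in-neighbour, as otherwise we could delete it. Let $uv$ be an arc with $u\neq v$, and suppose that no $x\ne u$ sees both $u$ and $v$. Delete $u$ and replace each arc $xu$, $x\neq u$, by $xv$. Out-degrees are preserved, and disjoint cycles of the new digraph give disjoint cycles of $D$. This contradicts minimality.

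So either $v$ has a loop, or each vertex of $N^-(v)$ has an in-neighbour in $N^-(v)$. In both cases $N^-(v)$ contains a cycle $C_v$. Each vertex lies on at most $d$ of the cycles $C_v$, and at least $n/2$ vertices $v$ have in-degree at most $2d$. Choosing greedily among their cycles gives $n/(4d^2)$ disjoint ones. Hence $n/(4d^2)\le k-1\le d/2$.
\end{proof}

A \emph{random colouring} of $U\subseteq V$ gives each vertex of $U$ at most one colour, independently and with prescribed probabilities. We identify a colour with its set of vertices.

\begin{lemma}\label{lem:sample}
Consider a random colouring of $U$ and a list of at most $d$ sets, each a colour or a union of colours. With probability $1-o(1)$, for every $x\in V$ and every listed set $X$, of probability $p$,
\[
\tfrac12p\deg_U(x)-5\ell\le\deg_X(x)\le2p\deg_U(x)+5\ell .
\]
Moreover, if one given listed set $X$ has $p\le d^{-0.98}$, then with probability $1-o(1)$ we have $\deg_X(x)\le3$ for all $x$ with $\deg_U(x)\le d^{1/10}$.
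\end{lemma}

\begin{proof}
By Markov's inequality for $\exp(\pm\deg_X(x))$, each of the two bounds fails with probability at most $\exp(-5\ell)\le d^{-5}$. The last property fails at a given $x$ with probability at most $(d^{1/10}p)^4\le d^{-3.5}$. We conclude by Lemma~\ref{lem:size} and the union bound.
\end{proof}

\subsection{Greedy packing}

The vertices of the set $K$ in the next lemma should be thought of as being worth half a cycle each.

\begin{lemma}\label{lem:greedy}
Let $\ell^{-20}\le\xi\le\ell^{-3}$ and $h\ge\ell^{250}$. Let $K,U\subseteq V$ be disjoint, with $\deg_U(x)\ge h$ for all $x\in V$. Call a cycle $C$ of $D[K\cup U]$ \emph{special} if $|C\cap K|\le1$, and then let $g(C)=2-|C\cap K|$ be its \emph{gain}. Call it \emph{thin} if $\deg_{C\cap U}(x)\le\tau\deg_U(x)$ for all $x\in V$. Then one of the following holds.
\begin{enumerate}[(i)]
\item There are disjoint special cycles of total gain at least $(1+\xi^2/2)h$.
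\item There are disjoint sets $K^+,X\subseteq U$ such that $|K^+|\le(1+200\xi)h$ and $\deg_X(x)\le2\xi\deg_U(x)$ for all $x\in V$. Moreover, every family of disjoint thin cycles, each avoiding $X$ and having at most one vertex in $K\cup K^+$, has fewer than $400\xi h$ members.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\zeta=\xi^2/100$ and $\eta=\zeta/(\tau h)$, so that $(\ln n)/\eta\le\zeta^2h$. For $Z\subseteq V$ let $L_x(Z)=h\deg_{Z\cap U}(x)/\deg_U(x)$.

We select disjoint thin special cycles one at a time. At any stage, let $X$ be the set of vertices of $U$ already used, and put
\[
L=\max_xL_x(X),\qquad \Psi=\sum_x\exp(\eta L_x(X)),\qquad \mu(x)=\exp(\eta L_x(X))/\Psi .
\]
For $Z\subseteq V$ let $w(Z)=\sum_x\mu(x)L_x(Z)$. This is a weight function with values in $[0,1]$ on vertices, which vanishes outside $U$. Let $\sigma$ be the sum of the weights that the selected cycles had when they were selected.

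A thin cycle $C$ has $\eta L_x(C)\le\zeta$ for all $x$. So selecting it multiplies $\Psi$ by at most $1+(1+\zeta)\eta w(C)$. Since initially $\Psi=n$, we always have
\begin{equation}\label{eq:load}
L\le(1+\zeta)\sigma+\zeta^2h .
\end{equation}
We also have $\eta\sum_x\mu(x)L_x(X)=\ln\Psi+\sum_x\mu(x)\ln\mu(x)\ge\eta L-\ln n$. With $\delta=h-L$, this yields
\begin{equation}\label{eq:total}
w(U\sm X)\le\min\{h,\ \delta+\zeta^2h\}.
\end{equation}

Every vertex has at least $\delta$ out-neighbours in $U\sm X$. Suppose that $\delta\ge\zeta h$, and partition $U\sm X$ uniformly at random into $p=\lceil2/\tau\rceil$ classes. The mean number of out-neighbours of a vertex in a class is at least $\zeta h/p$, and $\zeta^3h/p\ge\ell^{6}$. By Chernoff's bound, there is a partition in which all these numbers are within a factor $1\pm\zeta$ of their means. We call it a \emph{good partition}. Each of its classes induces a digraph with minimum out-degree at least $(1-\zeta)\delta/p$, all of whose cycles are thin.

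\emph{First phase.} While the total gain is less than $\xi h$, we select an unused thin special cycle with $w(C)\le(1-\xi)g(C)$, if there is one. Here \emph{unused} means disjoint from the cycles already selected.

\emph{Second phase.} Suppose that the gain has reached $\xi h$. While $\delta\ge\zeta h$, take a good partition. By~\eqref{eq:total}, its lightest class has weight at most $(1+\zeta)\delta/p$. This class contains a cycle of weight at most $2(1+3\zeta)$. Indeed, otherwise Lemma~\ref{lem:weights} applied to $w/(1+3\zeta)$ would give $(1-\zeta)(1+3\zeta)\le1+\zeta$. We select that cycle, which has gain $2$.

At the end $L>(1-\zeta)h$, so $\sigma\ge(1-3\zeta)h$ by~\eqref{eq:load}. If $G$ is the total gain, then $\sigma\le(1+3\zeta)G-\xi^2h$. Hence $G\ge(1+\xi^2/2)h$, and (i) holds.

It remains to treat the case where the first phase gets stuck. Then $\sigma\le\xi h$, so $L\le2\xi h$ by~\eqref{eq:load}. This is the required bound on $\deg_X(x)$.

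Define $w'=\min\{1,w/(1-2\xi)\}$ on $U\sm X$. A thin cycle $C\subseteq U\sm X$ has $w(C)>2-2\xi$. It follows that $w'(C)\ge2$, as one checks according to whether $w'$ takes the value $1$ never, once, or at least twice on $C$. We apply Lemma~\ref{lem:weights} to each class of a good partition and add up. With sums over $U\sm X$, we get
\[
(1-3\xi)h\le\sum w'-\tfrac1{16}\sum w'(1-w'),\qquad\text{while}\qquad \sum w'\le(1+3\xi)h\ \text{ by~\eqref{eq:total}}.
\]
So $\sum w'(1-w')\le96\xi h$. Let $K^+=\{v\in U\sm X:w'(v)>1/2\}$ and $I=U\sm(X\cup K^+)$. Then
\[
w(I)\le w'(I)\le192\xi h\qquad\text{and}\qquad |K^+|\le(1+3\xi)h+192\xi h .
\]

Finally, consider a family as in (ii). Fewer than $\xi h$ of its cycles contain an already used vertex of $K$. Any other cycle $C$ of the family has $w(C)>(1-\xi)g(C)$, and therefore $w(C\cap I)>1-2\xi\ge1/2$. There are at most $384\xi h$ such cycles, and (ii) follows.
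\end{proof}

Let $t$ be an integer with $\ell^{250}\le t\le d/\ell^{19}$. A \emph{core of error $t$} is a pair $(K,U)$ of disjoint subsets of $V$ with the following properties.
\begin{enumerate}[(C1)]
\item $|K|\le d+t$.
\item $\deg_U(x)\ge\frac12\deg_{V\sm K}(x)-t$ for all $x\in V$.
\item $D[K\cup U]$ does not contain $t$ disjoint cycles $C$, each satisfying $|C\cap K|\le1$ and $\deg_C(x)\le\tau\max\{t,\deg_U(x)\}$ for all $x\in V$.
\end{enumerate}

\begin{observation}\label{obs:core}
$D$ has a core.
\end{observation}

\begin{proof}
Apply Lemma~\ref{lem:greedy} with $K=\emptyset$, $U=V$, $h=d$ and $\xi=\ell^{-20}$. Outcome (i) would give more than $d/2$, hence at least $k$, disjoint cycles. So (ii) holds, and $(K^+,V\sm(K^+\cup X))$ is a core of error $\lceil400\xi d\rceil$.
\end{proof}

\subsection{Frames}

Let $s\ge1$, and let $K$ be a set of $2k-s$ vertices, called \emph{owners}. Put $R=V\sm K$ and $a(x)=\deg_R(x)$. As all out-degrees equal $2k-1$,
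\begin{equation}\label{eq:miss}
\text{every vertex $x$ misses exactly $a(x)-s+1$ owners.}
\end{equation}
An \emph{end} is a vertex $x$ with $a(x)\le M$. A \emph{leg} of an owner $v$ is a path which starts at $v$, contains no other owner, and contains an end.

A \emph{frame of defect $s$} consists of such a set $K$, a leg $B_v$ for every owner $v$ (its \emph{base leg}), and a second leg $Z_v$ for some owners $v$ (its \emph{probe}), with the following properties.
\begin{enumerate}[(F1)]
\item The last vertex of each of these legs is an end, and legs of different owners are disjoint.
\item Every owner is seen by the last vertices of at least $100M$ probes.
\item Every vertex $x$ has at most $\rho(a(x)+s)$ out-neighbours in $R$ which lie on base legs or probes.
\item If $s\le d^{1/100}$, then every $x$ with $a(x)\le d^{1/10}$ has at most three out-neighbours in $R$ which lie on base legs.
\end{enumerate}

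A \emph{system of legs} is a family of disjoint legs, at most one for each owner. The next lemma is the source of our contradictions.

\begin{lemma}\label{lem:win}
Fix a frame. Let $\mathcal C$ be a family of disjoint cycles, and let $(P_v)_{v\in K'}$ be a system of legs avoiding them. Suppose that $|K\sm K'|\le M$, and that the cycles and the legs $P_v\ne B_v$ together meet at most $M$ probes. Then $2|\mathcal C|+|K'|<2k$.
\end{lemma}

\begin{proof}
Replace $P_v$ by $Z_v$ whenever $v\in K'$ has a probe which is not among the probes just mentioned. In that case $P_v$ was $B_v$, so the legs remain disjoint by (F1). At most $2M$ probes are left out. Shorten the other legs so that they stop at an end. Let $u_v$ be the last vertex of the leg of $v$. It misses at most $M$ owners by~\eqref{eq:miss}.

Define a graph on $K'$ in which distinct $v,v'$ are adjacent if $u_v$ sees $v'$ and $u_{v'}$ sees $v$. The legs of two adjacent owners together form a cycle. By (F2), the graph has minimum degree at least $96M$. It has at most $M|K'|$ non-edges, so at most $8M$ vertices have more than $|K'|/4$ non-neighbours. We cover these vertices greedily by a matching with at most $16M$ vertices. The remaining graph has minimum degree at least $3|K'|/4-1-16M\ge|K'|/2$, and Dirac's theorem applies. So $D$ has $|\mathcal C|+\lfloor|K'|/2\rfloor$ disjoint cycles, and this number is less than $k$.
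\end{proof}

\begin{lemma}\label{lem:frame}
If $D$ has a core of error $t$, then it has a frame of defect $s=10^5t\ell^2$.
\end{lemma}

\begin{proof}
Let $(K_0,U)$ be the core, and let $a_0(x)=\deg_{V\sm K_0}(x)$. Put
\[
m=73t\ell,\qquad h_0=70t\ell,\qquad h_1=70m\ell,\qquad h_2=M/2 .
\]
We colour $U$ at random with three palettes.
\begin{itemize}
\item Palette $0$ has $t$ colours, each of probability $1/(3t)$.
\item Palette $1$ has $m$ colours, each of probability $1/(3m)$.
\item Palette $2$ has $m$ colours, each of probability $30\ell/h_2$.
\end{itemize}
The total probability of palette $2$ is $2190\,t\ell^{10}/d$. This is at most $\rho/4$, and at most $d^{-0.98}$ if $s\le d^{1/100}$. Fix a colouring satisfying Lemma~\ref{lem:sample} for all the colours and for the union of palette $2$. By (C2), a vertex with $a_0(x)>h_i$ has an out-neighbour in each colour of palette $i$.

Every colour has probability at most $1/(3t)$. So a cycle $C$ which lies in two colours, apart from at most one vertex of $K_0$, satisfies
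\[
\deg_C(x)\le2\deg_U(x)/t+10\ell+1\le\tau\max\{t,\deg_U(x)\}
\]
for all $x$. By (C3) there are no $t$ disjoint cycles of this kind. In particular, some vertex has $a_0(x)\le h_0$, since otherwise each colour of palette $0$ would contain a cycle. Hence $|K_0|\ge d-h_0$.

Let $i\in\{1,2\}$. We claim that there are disjoint paths, one from each vertex of $K_0$, which otherwise lie in palette $i$, use at most one colour each, and stop at vertices with $a_0\le h_i$.

For each colour $c$ of palette $i$ and each $x\in K_0\cup c$ with $a_0(x)>h_i$, choose an out-neighbour $\phi_c(x)\in c$. The arcs $x\phi_c(x)$ with $x\in c$ split $c$ into components. Each component either contains a cycle, or is an in-tree whose root has $a_0\le h_i$. We say that $v\in K_0$ \emph{enters} the component containing $\phi_c(v)$. A component is \emph{bad} if it contains a cycle or is entered by at least $72t\ell$ vertices.

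Suppose that palette $i$ has $t$ bad components. We assign to them distinct colours of palette $0$, and find one cycle for each. If the component has no cycle, we walk from its root through the assigned colour as long as $a_0>h_0$. Either the walk closes a cycle, or it reaches a vertex $x$ with $a_0(x)\le h_0$. By (C1), such an $x$ misses at most $h_0+t$ vertices of $K_0$. So it sees at least $t$ vertices entering the component, and we close a cycle through one that has not been used yet. This gives $t$ disjoint cycles of the forbidden kind.

Thus there are fewer than $t$ bad components. Each $v\in K_0$ with $a_0(v)>h_i$ enters at least $m-t\ge72t\ell$ components which are not bad, and each of these is entered by fewer than $72t\ell$ vertices. By Hall's theorem, these vertices $v$ can be matched to distinct components which they enter and which are not bad. We follow each matched component to its root, and give the other vertices of $K_0$ one-vertex paths. This proves the claim.

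The paths for $i=2$ will be the base legs. Among the paths for $i=1$, we keep the one-vertex paths and those in the $\lfloor\rho m/2\rfloor$ most used colours. There are at least $\rho|K_0|/3$ of them, and they will be the probes. The last vertex of each misses at most $h_1+t$ vertices of $K_0$. So all but at most $2(h_1+t)$ vertices of $K_0$ are seen by at least half of these last vertices. As $d-h_0-2(h_1+t)\ge2k-s$, we can choose a set $K$ of $2k-s$ such vertices. We discard the paths starting in $K_0\sm K$, a set of size at most $s+t$.

We have $a_0(x)\le a(x)\le a_0(x)+s+t$, and $h_1\le h_2$ and $s+t\le M/2$. This gives (F1). Property (F2) holds because $\rho|K_0|/6-s-t\ge100M$. By Lemma~\ref{lem:sample}, a vertex $x$ has at most $\rho a(x)/2+5\ell$ out-neighbours in palette $2$, and at most $\rho a(x)/3+\frac52\rho m\ell$ in the kept colours of palette $1$. This gives (F3). Finally, (F4) is the last part of Lemma~\ref{lem:sample}.
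\end{proof}

A frame in turn produces a core of smaller error, which yields the following.

\begin{lemma}\label{lem:small}
$D$ has a frame of defect $s$ with $\ell^{250}\le s\le\ell^{254}$.
\end{lemma}

\begin{proof}
By Observation~\ref{obs:core}, we can take a core of minimum error $t$. Consider the frame of defect $s=10^5t\ell^2$ given by Lemma~\ref{lem:frame}. It suffices to show that $t<\ell^{251}$, so suppose otherwise.

Let $U$ be the set of vertices of $R$ on no base leg and no probe. By~\eqref{eq:miss} we have $a(x)\ge s-1$. So (F3) gives $\deg_U(x)\ge h$ for all $x$, where $h=(1-3\rho)s$. We apply Lemma~\ref{lem:greedy} with $\xi=\ell^{-3}$.

In outcome (i), the total gain is at least $(1+\xi^2/2)h\ge s$. Keep at most $s$ of the cycles, with total gain at least $s$, and keep the base legs of the owners that they avoid. Then $2|\mathcal C|+|K'|\ge s+|K|=2k$. The cycles meet at most $s\le M$ probes, and this contradicts Lemma~\ref{lem:win}.

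So (ii) holds. Put $K_1=K\cup K^+$, $U_1=U\sm(K^+\cup X)$ and $t_1=\lceil400\xi s\rceil$. Then $\ell^{250}\le t_1<t$. We check that $(K_1,U_1)$ is a core of error $t_1$.

First, $|K_1|\le2k-s+(1+200\xi)s\le d+t_1$. Next, let $a_1(x)=\deg_{V\sm K_1}(x)$, so that $a(x)\le a_1(x)+2s$. Then
\[
\deg_{U_1}(x)\ge a_1(x)-(\rho+2\xi)a(x)-\rho s\ge\tfrac12a_1(x)-t_1 .
\]
Finally, $\max\{t_1,\deg_{U_1}(x)\}\le\deg_U(x)$. So the cycles considered in (C3) are thin, and (C3) follows from (ii). This contradicts the choice of $t$.
\end{proof}

\section{The last cycles}\label{sec:last}

\subsection{Colours and branches}

We fix the frame of Lemma~\ref{lem:small}. Since $k$ is large, $s^{300}\le d^{1/100}\le M$. A vertex $x$ is \emph{big} if $a(x)>s^3$, and \emph{small} otherwise. By~\eqref{eq:miss}, a small vertex misses at most $s^3$ owners.

Let $U$ be the set of vertices of $R$ on no base leg and no probe. By (F3), $\deg_U(x)\ge a(x)/2-s$. We colour $U$ at random with $\lfloor d^{1/100}\rfloor$ \emph{leg colours}, each of probability $d^{-0.99}$, and $13s$ \emph{closing colours}, each of probability $1/(26s)$. By Lemma~\ref{lem:sample} and (F4), we can fix a colouring with the following properties.
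\begin{enumerate}[(P1)]
\item A vertex which is not an end has at least two out-neighbours in each leg colour.
\item A big vertex has at least $s$ out-neighbours in each closing colour.
\item A small vertex has at most six out-neighbours in $R$ which lie on base legs or have leg colours.
\end{enumerate}

Lemma~\ref{lem:win} will be used in the following form.

\begin{observation}\label{obs:win}
Consider a system of legs in which at most $r$ owners have no leg. Suppose that there are $j$ disjoint cycles, each meeting at most one of these legs, with $r+j\le M$. Suppose also that the cycles and the non-base legs together meet at most $M$ probes. Then $j<s+r$.
\end{observation}

\begin{proof}
After deleting the legs met by the cycles, Lemma~\ref{lem:win} gives $2j+(2k-s-r-j)<2k$.
\end{proof}

In particular, fewer than $s$ colours contain a cycle. We call the other colours \emph{acyclic}.

A path from an owner $v$ is \emph{private} if each of its vertices lies on $B_v$ or has a leg colour. Such a path meets no base leg or probe of another owner.

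A path or an in-tree is \emph{regular} if, for each of its arcs $xy$ such that $x$ is big and has a closing colour, $y$ has the same colour. Private paths and probes are regular. A path is \emph{admissible} if it is regular, contains no owner except possibly its first vertex, and meets at most seven base legs.

A \emph{branch} $(W,J,(P_v)_{v\in J})$ consists of:
\begin{itemize}
\item an admissible path $W$ starting at an owner $v_0$, the \emph{origin};
\item a set $J$ of at most seven owners, containing all those whose base legs meet $W$;
\item disjoint private legs $P_v$ for $v\in J$, where $P_{v_0}=B_{v_0}$ and all the others avoid $W$.
\end{itemize}
So the owners disturbed by $W$, other than the origin, are given replacement legs. The \emph{footprint} of the branch is the union of $W$ and of all $B_v$ and $P_v$ with $v\in J$. It is covered by at most $14$ admissible paths. A probe or a private path from $v$ is the path of a branch with $J=\{v\}$.

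\subsection{Trees and crossings}

We first show that many owners cannot be led to one vertex, unless many of their routes merge at the same place.

\begin{lemma}\label{lem:tree}
Let $T$ be a regular in-tree whose leaves are owners, in which every vertex has at most $\Delta$ children, $\Delta\geq1$. Suppose that there is a system of private legs, for all but at most seven owners, such that each path of $T$ from a leaf to the root meets at most one of these legs. Suppose also that $T$ and the non-base legs together meet at most $M$ probes. Then $T$ has fewer than $s^5\Delta$ leaves.
\end{lemma}

\begin{proof}
Suppose otherwise. Take a deepest vertex with more than $s^3$ leaves of $T$ among its descendants, and remove it together with its descendants. This removes at most $s^3\Delta$ leaves of $T$. Repeating this in what remains, we obtain disjoint subtrees $T_1,\dots,T_{6s}$, each containing more than $s^3$ leaves of $T$. Let $z_i$ be the root of $T_i$. Choose distinct acyclic closing colours $c_1,\dots,c_{6s}$ containing none of these roots.

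We build a path $Q_i$ from $z_i$. While the current vertex is big, we move to an out-neighbour in $c_i$, which exists by (P2). If the current vertex has colour $c_i$ and lies in some $T_j$, we always move to its parent. This parent lies in $T_j$, because the current vertex is not $z_j$, and it has colour $c_i$ by regularity. As $c_i$ is acyclic, $Q_i$ stops at a small vertex $x_i$.

The paths $Q_i$ are disjoint, and $Q_i-z_i$ meets at most one of the trees $T_j$. By Tur\'an's theorem, there is a set $I$ of $2s$ indices such that $Q_i$ avoids $T_j$ for all distinct $i,j\in I$.

Let $i\in I$. If $Q_i-z_i$ meets $T_i$, we follow $Q_i$ to the first such vertex and return to $z_i$ in $T_i$. Otherwise, we use that the small vertex $x_i$ sees one of the leaves of $T$ in $T_i$: we go from this leaf to $z_i$ in $T_i$, and then follow $Q_i$. In both cases we get a cycle made of a path of $T_i$ and of vertices of colour $c_i$. It meets at most one leg of the system. These $2s\ge s+7$ disjoint cycles contradict Observation~\ref{obs:win}.
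\end{proof}

\begin{lemma}\label{lem:cross}
Let $Q$ be an admissible path. Then $Q$ meets fewer than $s^6$ probes. Moreover, in any family of branches with pairwise disjoint footprints, $Q$ meets fewer than $s^6$ footprints.
\end{lemma}

\begin{proof}
We first prove the second statement under the extra assumption that $Q$, and the path of each branch, meet at most $s^6$ probes.

Suppose that $Q$ meets the footprints of $s^6$ branches. At most seven owners have a base leg meeting $Q$. We give these owners no leg, and discard the at most seven branches whose sets $J$ contain one of them. For each remaining branch $(W,J,(P_v))$ we choose a path from an owner to $Q$.
\begin{itemize}
\item If $Q$ meets some $P_v$, we take the initial segment of $P_v$ up to its first vertex on $Q$. The owners of $J$ keep their base legs.
\item Otherwise $Q$ meets $W$, and we take the initial segment of $W$ up to its first vertex on $Q$. The owners of $J$ receive the legs $P_v$.
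\end{itemize}
All other owners keep their base legs. In the resulting system of legs, $Q$ meets no leg, and each chosen segment meets only the leg of its first vertex.

The segments are disjoint. Together with the part of $Q$ from the first junction onwards, they form a regular in-tree in which every vertex has at most two children. This tree has at least $s^6-7\ge2s^5$ leaves. The tree and the non-base legs meet at most $s^{13}$ probes. This contradicts Lemma~\ref{lem:tree}.

Now the probes form a family of branches with disjoint footprints. If an admissible path met at least $s^6$ probes, then one of its subpaths would meet exactly $s^6$, which we have just excluded. This proves the first statement, and shows that the extra assumption always holds.
\end{proof}

\subsection{Exploration}

The following lemma is where the exact value $d=2k-1$ is essential, through~\eqref{eq:miss}.

\begin{lemma}\label{lem:explore}
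Let $Y\subseteq R$ with $|Y|<s$, let $v_0$ be an owner whose base leg avoids $Y$, and let $\Pi$ be a set of six acyclic leg colours. Then there are a branch $(W,J,(P_v))$ with origin $v_0$, and a private path $P^+$ from an owner in $J$, such that:
\begin{enumerate}[(i)]
\item $W$ begins with $B_{v_0}$ and avoids $Y$;
\item the paths $P_v$ and $P^+$ use no colour outside $\Pi$;
\item $W\cup P^+$ contains a cycle which meets at most one of the legs $P_v$, $v\in J$;
\item for every $v\in J$, either $W$ meets $B_v$, or the last vertex of $W$ is small and sees a vertex of $B_v\sm(K\cup Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the branches satisfying (i) in which the owners $v\in J\sm\{v_0\}$ are assigned distinct colours $c(v)\in\Pi$, and in which each such $v$ has the following three properties.
\begin{itemize}
\item $W$ meets $B_v$.
\item $P_v$ is an initial segment of $B_v$, followed by zero or more vertices of colour $c(v)$.
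\item Some vertex of $P_v$ sees a vertex of $W\sm B_{v_0}$.
\end{itemize}
One such branch is given by $W=B_{v_0}$ and $J=\{v_0\}$. Choose one with $W$ as long as possible, and let $x$ be the last vertex of $W$. The \emph{current leg} of an owner $v$ is $P_v$ if $v\in J$, and $B_v$ otherwise. The current legs are disjoint, and $W$ meets only that of $v_0$.

If $x$ sees a vertex of $W$, then $W$ contains a cycle. In this case we are done, with $P^+$ reduced to $v_0$. If $x$ sees some $v\in J\sm\{v_0\}$, we follow $P_v$ to a vertex which sees $W\sm B_{v_0}$, and then follow $W$ to $x$. This closes a cycle which meets only the leg $P_v$, and we are done with $P^+=P_v$.

We may therefore assume that $x$ sees no vertex of $W$, and that the set $F$ of owners missed by $x$ contains $J$. Let $A$ be the set of out-neighbours of $x$ in $R\sm Y$. By~\eqref{eq:miss},
\begin{equation}\label{eq:count}
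|A|\ge a(x)-(s-1)=|F|\ge|J| .
\end{equation}

If $x$ were big, (P2) would give a vertex of $A$ with a closing colour, equal to that of $x$ if $x$ has one. We could append this vertex to $W$. So $x$ is small. Similarly, a vertex of $A$ on no current leg could be appended to $W$. So every vertex of $A$ lies on the current leg of an owner other than $v_0$. By (P3) and~\eqref{eq:count}, we have $|J|\le6$.

Let $v$ be an owner whose current leg $P$ meets $A$. Let $y$ be the last vertex of $A$ on $P$, and let $b$ be its predecessor on $P$. If $v\notin J$, let $c(v)$ be a colour of $\Pi$ not yet assigned. We build a private leg $P'$ of $v$ which contains $P[v,b]$ and avoids $y$. If $P[v,b]$ contains an end, we take $P'=P[v,b]$. Otherwise we continue from $b$ through vertices of colour $c(v)$ other than $y$, until we reach an end. This is possible by (P1), and no vertex is repeated because $c(v)$ is acyclic. The leg $P'$ avoids the current legs of all other owners.

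Suppose that $P'$ avoids $W$. Then we can append $y$ to $W$, put $v$ in $J$ and set $P_v=P'$. The arc $by$ gives the third property above, and we contradict the choice of $W$.

So $P'$ meets $W$. Let $z$ be its first vertex on $W$. It comes after $b$ and has colour $c(v)$, so $z\notin B_{v_0}$. Suppose that $x$ sees a vertex $y'$ of $P[v,b]$, possibly $y'=v$. Then $P'[y',z]$ and $W[z,x]$ form a cycle which meets no current leg other than $P$. We are done with $P^+=P'$, after adding $v$ to $J$ with $P_v=B_v$ if it was not there. For such an added owner, the vertex $y$ gives (iv).

In the only remaining case, every owner $v$ whose current leg meets $A$ belongs to $F\sm\{v_0\}$, and its leg contains exactly one vertex of $A$. Since $v_0\in F$, this gives $|A|\le|F|-1$, which contradicts~\eqref{eq:count}.
\end{proof}

A \emph{fan} to a vertex $y$ is a family of $s^8$ branches with pairwise disjoint footprints, such that the last vertex of each of their paths sees $y$.

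\begin{lemma}\label{lem:fan}
For every $Y\subseteq R$ with $|Y|<s$, there is a fan to some vertex of $R\sm Y$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:explore} to $s^{200}$ distinct origins $v_i$, with pairwise disjoint sets of colours. Denote the resulting objects by $W_i$, $J_i$, $P_{i,v}$ and $P_i^+$.

Each set $J_i$ has size at most seven, and occurs for at most seven origins. By the theorem of Erd\H{o}s and Rado, there are $s^{23}$ indices whose sets $J_i$ pairwise intersect in the same set $J_0$. We keep these, except for the at most seven with $v_i\in J_0$.

The \emph{side paths} of $i$ are the legs $P_{i,v}$ with $v\in J_i\sm J_0$, together with $P_i^+$ if it starts outside $J_0$. Side paths of different indices, viewed as branches, have disjoint footprints. By Lemma~\ref{lem:cross}, each $W_i$ meets side paths of fewer than $s^6$ other indices. By Tur\'an's theorem, we can keep $s^{16}$ indices such that no $W_i$ meets a side path of another index.

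We use the following system of legs. An owner $v\in J_i\sm J_0$ receives $P_{i,v}$, the owners of $J_0$ receive no leg, and all other owners keep their base legs. In this system, $W_i$ meets only the leg $B_{v_i}$. By Lemma~\ref{lem:cross}, all the paths considered in this proof together meet at most $M$ probes.

If $J_0=\emptyset$, put $W_i'=W_i$. Otherwise, let $W'_i$ be the initial segment of $W_i$ up to its first vertex on $\bigcup_{v\in J_0}B_v$. If there is no such vertex, we use (iv) and obtain $W_i'$ by appending to $W_i$ a vertex of this union. In all cases $W_i'$ is regular and avoids $Y$.

We now build a regular forest of in-trees. We start with the paths $B_v$, $v\in J_0$, and add the paths $W_i'$ in turn, each up to its first vertex already in the forest, if there is one. If $J_0\ne\emptyset$, the forest has at most seven trees. If $J_0=\emptyset$, each tree is started by a whole path $W_i$, and these paths are pairwise disjoint. The corresponding cycles given by (iii) are then disjoint, and each meets at most one leg of the system. So by Observation~\ref{obs:win} there are fewer than $s$ trees.

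In both cases, some tree contains at least $s^{15}$ origins. Let $T$ be the union of the paths from these origins to the root. No $W_j'$ with $j\ne i$ meets $B_{v_i}$, which is an initial segment of $W_i'$. Hence the origins are the leaves of $T$, and the path from $v_i$ to the root meets no leg of the system other than $B_{v_i}$. By Lemma~\ref{lem:tree}, some vertex $y$ of $T$ has more than $s^8+1$ children.

At most one arc of $T$ into $y$ belongs to a base leg of an owner in $J_0$. The other arcs into $y$ were added with distinct paths $W'_i$. In particular $y\in R\sm Y$. For $s^8$ such indices $i$, let $W_i''$ be the part of $W_i'$ before $y$. These paths lie in the subtrees of distinct children of $y$, so they are disjoint. They also avoid the base legs of $J_0$. Therefore the triples $(W_i'',J_i\sm J_0,(P_{i,v})_{v\in J_i\sm J_0})$ are branches with pairwise disjoint footprints, and they form a fan to $y$.
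\end{proof}

\subsection{Proof of the main result}

We can now put the fans together.

\begin{theorem}\label{thm:main}
There is a constant $k_0$ such that, for every $k\ge k_0$, every digraph with minimum out-degree at least $2k-1$ contains $k$ vertex-disjoint directed cycles. That is, $f(k)=2k-1$ for all $k\ge k_0$.
\end{theorem}

\begin{proof}
Suppose that the statement fails for a sufficiently large $k$, and keep the notation above. Applying Lemma~\ref{lem:fan} $s$ times, we obtain a set $Y=\{y_1,\dots,y_s\}\subseteq R$ of $s$ vertices and a fan $\mathcal F_i$ to each $y_i$.

Let $K_Y$ be the set of the at most $s$ owners whose base legs meet $Y$. By (P1), we can give each $v\in K_Y$ a new leg $P_v'$, by walking from $v$ through a leg colour until we reach an end. By (P2), we can build for each $i$ a path $Q_i$ from $y_i$ to a small vertex $x_i$, by walking through a closing colour. For all these walks we use distinct acyclic colours containing no vertex of $Y$. So the paths $P_v'$ and $Q_i$ are pairwise disjoint. Each $P'_v$, and each non-empty $Q_i-y_i$, is admissible.

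For $i=1,\dots,s$ in turn, we choose a branch of $\mathcal F_i$ whose origin is seen by $x_i$, and whose footprint avoids all the paths $P_v'$ and $Q_j$ and all the footprints chosen before. By Lemma~\ref{lem:cross}, the number of branches excluded is at most
\[
s^3+s+2s\cdot s^6+14s\cdot s^6<s^8,
\]
so the choice is possible. The path of the chosen branch, followed by $Q_i$, forms a cycle $C_i$. The cycles $C_1,\dots,C_s$ are disjoint.

The sets $J$ of the chosen branches are pairwise disjoint and avoid $K_Y$. We give their owners the legs of the corresponding branches, we give each $v\in K_Y$ the leg $P_v'$, and we let all other owners keep their base legs. This is a system of legs for all owners, and $C_i$ meets only the leg of its origin. By Lemma~\ref{lem:cross}, the cycles and the non-base legs meet at most $s^8\le M$ probes. This contradicts Observation~\ref{obs:win} with $r=0$ and $j=s$.
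\end{proof}

The theorem also gives a bound for arc-disjoint packings, the setting of~\cite{BBT18}.

\begin{corollary}
There is a constant $c$ such that every digraph with minimum out-degree at least $\delta$ has at least $\lfloor(\delta+1)^2/4\rfloor-c$ arc-disjoint cycles.
\end{corollary}

\begin{proof}
Deleting the arcs of a family of disjoint cycles lowers each out-degree by at most one. So for $i=\delta,\delta-1,\dots,2k_0$ in turn, Theorem~\ref{thm:main} lets us extract $\lceil i/2\rceil$ cycles. It remains to note that $\sum_{i=1}^{\delta}\lceil i/2\rceil=\lfloor(\delta+1)^2/4\rfloor$.
\end{proof}

\end{document}
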